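\documentclass[a4paper,12pt]{article}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{enumitem}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\RT}{\mathbf{RT}}
\DeclareMathOperator{\dist}{dist}

\title{Ramsey-Tur\'an densities not attained by cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By the Erd\H{o}s-Stone theorem, every graph has the same Tur\'an density as some clique. We show that this fails for host graphs with sublinear independence number. We give an explicit graph $H$ with $\RT(n,H,o(n)) = (1/16+o(1))n^2$, and more generally we find a new Ramsey-Tur\'an density inside each of the intervals left open by Erd\H{o}s, Hajnal, S\'os and Szemer\'edi in 1983. We also prove the conjecture of Balogh, McDowell, Molla and Mycroft that, when $3$ divides $n$, minimum degree $n/6+o(n)$ forces a perfect triangle-tiling in a $K_4$-free graph with sublinear independence number.
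\end{abstract}

\section{Introduction}

The \emph{Ramsey-Tur\'an number} $\RT(n,H,m)$ is the largest number of edges in an $H$-free graph $G$ on $n$ vertices whose independence number $\alpha(G)$ is at most $m$. The \emph{Ramsey-Tur\'an density} of $H$ is
$$\theta(H) := \lim_{\gamma \to 0}\ \limsup_{n \to \infty} \frac{\RT(n,H,\gamma n)}{n^2}.$$
The \emph{vertex arboricity} of $H$ is the least $\ell$ for which $V(H)$ can be partitioned into $\ell$ sets that induce forests. A \emph{triangle-tiling} is a set of vertex-disjoint triangles, and it is \emph{perfect} if it covers the whole vertex set. We call a path on three vertices a \emph{cherry}.

When the independence number is unrestricted, the theorem of Erd\H{o}s, Stone and Simonovits~\cite{ESi,ESt} shows that every graph has the same extremal density as a clique. In the Ramsey-Tur\'an setting, odd cliques were handled by Erd\H{o}s and S\'os~\cite{ES}, and $K_4$ by Szemer\'edi~\cite{Sz} and by Bollob\'as and Erd\H{o}s~\cite{BE}. Erd\H{o}s, Hajnal, S\'os and Szemer\'edi~\cite{EHSS} settled the remaining cliques, and came close to an Erd\H{o}s-Stone theorem with vertex arboricity in place of chromatic number.

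\begin{theorem}[\cite{BE,EHSS,ES,Sz}] \label{known}
If $H$ has vertex arboricity $\ell \geq 2$, then
$$\frac{\ell-2}{2\ell-2} = \theta(K_{2\ell-1}) \leq \theta(H) \leq \theta(K_{2\ell}) = \frac{3\ell-5}{6\ell-4}.$$
\end{theorem}

So all Ramsey-Tur\'an densities lie in $[0,\frac18] \cup [\frac14,\frac27] \cup [\frac13,\frac7{20}] \cup \cdots$, and cliques attain exactly the endpoints of these intervals. This leaves open whether every graph has the Ramsey-Tur\'an density of a clique; see~\cite{BL,SS} for background. Our main result shows that the answer is negative in every one of the intervals, and determines a new density in each.

\begin{theorem} \label{main}
For every $\ell \geq 2$ there is a graph $H_\ell$ with
$$\theta(H_\ell) = \frac{7\ell-13}{14\ell-12}.$$
In particular $\theta(K_{2\ell-1}) < \theta(H_\ell) < \theta(K_{2\ell})$, and $\theta(H_2) = \frac1{16} = \frac12\theta(K_4)$.
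\end{theorem}

The graphs $H_\ell$ are explicit, and $H_2$ has $64$ vertices. They are built from the following configuration. Given disjoint sets $A, B \subseteq V(G)$, an \emph{$(A,B)$-hook} consists of a cherry $xyx'$ in $G[A]$, a cherry $wzw'$ in $G[B]$, and the five edges
$$xw, \quad xz, \quad x'w, \quad x'z, \quad yw'.$$
The definition is not symmetric in $A$ and $B$. The proof of Theorem~\ref{known} distinguishes regular pairs only according to whether their density exceeds $0$ or $1/2$. Hooks reveal a third threshold, at density $1/4$.

\begin{theorem} \label{hook}
\leavevmode
\begin{enumerate}[label=(\alph*), noitemsep]
\item For every $\eta > 0$ there exists $\gamma > 0$ with the following property. If $A$ and $B$ are disjoint non-empty sets of vertices in a graph $G$ with $\alpha(G[A]) \leq \gamma|A|$, $\alpha(G[B]) \leq \gamma|B|$ and $e(A,B) \geq (1/4+\eta)|A||B|$, then $G$ contains an $(A,B)$-hook.
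\item For all $\eta, \gamma > 0$ and all sufficiently large disjoint sets $A$ and $B$, there is a graph $G$ on $A \cup B$ with no $(A,B)$-hook in which $G[A]$ and $G[B]$ have girth at least five, $\alpha(G[A]) \leq \gamma|A|$, $\alpha(G[B]) \leq \gamma|B|$, and each vertex of $A$ has at least $(1/4-\eta)|B|$ neighbours in $B$.
\end{enumerate}
\end{theorem}

The construction for~(b) treats the two sides differently. The graph on $A$ is a sparse version of one side of the Bollob\'as-Erd\H{o}s graph. The graph on $B$ comes from a Gaussian space with a separate coordinate for each vertex of this first graph, and its independence number is bounded by means of a junta theorem.

Ramsey-Tur\'an densities also govern tiling problems in graphs with sublinear independence number, a subject initiated by Balogh, Molla and Sharifzadeh~\cite{BMS} and developed in, for example,~\cite{CHWY,HMWY,KSu,NP}. Balogh, McDowell, Molla and Mycroft~\cite{BMMM} found the asymptotic minimum degree threshold for a perfect triangle-tiling in $K_r$-free graphs of this kind for each $r \geq 5$. For $r = 4$ they conjectured that the threshold is $n/6$ \cite[Conjecture~5.3]{BMMM}, and they outlined a proof that this degree gives an almost-perfect tiling. We prove their conjecture in a more general form.

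\begin{theorem} \label{tiling}
For every graph $H$ of vertex arboricity two and every $\omega > 0$ there exist $n_0, \gamma > 0$ with the following property. If $n \geq n_0$ is a multiple of $3$, and $G$ is an $H$-free graph on $n$ vertices with $\delta(G) \geq \left(\frac43\theta(H)+\omega\right)n$ and $\alpha(G) \leq \gamma n$, then $G$ has a perfect triangle-tiling.
\end{theorem}

The constant $\frac43\theta(H)$ equals $1/6$ for $H = K_4$ and $1/12$ for $H = H_2$. Both values are best possible, as we explain in Section~\ref{sec:questions}.

\section{Notation and preliminary results}

We put $[k] := \{1,\dots,k\}$ and $d(A,B) := e(A,B)/(|A||B|)$. The \emph{join} of several graphs is their disjoint union together with all edges between different graphs. Hierarchies of constants are read from right to left, so $x \ll y$ means that $x > 0$ is small enough in terms of $y$. Large numbers are treated as integers when rounding is harmless.

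We shall twice use the following consequence of the inequality $\binom r2 \geq r-1$, applied to the number $r$ of sets containing each point.

\begin{lemma} \label{overlap}
If $S_1,\dots,S_s$ are subsets of a non-empty finite set $\Omega$ with $s \leq D$ and $\sum_i |S_i| \geq 2|\Omega|$, then $|S_i \cap S_j| \geq |\Omega|/D^2$ for some $i \neq j$.
\end{lemma}

\subsection{Regularity}

A pair $(A,B)$ is \emph{$\eps$-regular} if $|d(X,Y)-d(A,B)| \leq \eps$ whenever $X \subseteq A$ and $Y \subseteq B$ satisfy $|X| \geq \eps|A|$ and $|Y| \geq \eps|B|$. For any such $Y$, all but at most $\eps|A|$ vertices of $A$ then have at least $(d(A,B)-\eps)|Y|$ neighbours in $Y$. The next statement is the degree form of the Regularity Lemma~\cite[Theorem~1.10]{KS}, with the edges inside the clusters restored.

\begin{theorem} \label{reglem}
Suppose that $1/n \ll 1/T \ll \eps \ll d$. Every graph $G$ on $n$ vertices has a spanning subgraph $G'$ and disjoint \emph{clusters} $V_1,\dots,V_k$ of equal size $m$ such that
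\begin{enumerate}[label=(\alph*), noitemsep]
\item $k \leq T$ and $km \geq (1-\eps)n$,
\item $G'[V_i] = G[V_i]$ for each $i$,
\item in $G'$ each pair of clusters is either empty or $\eps$-regular of density at least $d$, and
\item in $G'$ each vertex $v$ of a cluster has at least $\deg_G(v)-(d+2\eps)n$ neighbours in the other clusters.
\end{enumerate}
\end{theorem}

We write $d_{ij}$ for the density of $(V_i,V_j)$ in $G'$, with $d_{ii} := 0$. The \emph{reduced graph} $R$ has vertex set $[k]$, and its edges are the pairs $ij$ with $d_{ij} > 0$. By~(a) and~(d),
\begin{equation} \label{eq:reduced}
\frac1{k^2}\sum_{i,j \in [k]} d_{ij} \geq \frac{2e(G)}{n^2}-2d, \qquad \text{and} \qquad \frac1k\sum_{j \in [k]} d_{ij} \geq \frac{\delta(G)}{n}-2d \ \text{ for each } i.
\end{equation}

\subsection{Sparse graphs with small independence number}

Greedy colouring shows that any set of more than $D\alpha(G)$ vertices of $G$ induces a subgraph of maximum degree at least $D$. We use this fact without further comment.

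\begin{lemma} \label{nearregular}
For each positive integer $D$, every graph $G$ has a spanning subgraph of maximum degree at most $D$ in which at most $D\alpha(G)$ vertices have degree less than $D$.
\end{lemma}

\begin{proof}
Let $F \subseteq G$ be edge-maximal subject to $\Delta(F) \leq D$, and let $U$ be the set of vertices of degree less than $D$ in $F$. Then $G[U] = F[U]$, so $|U| \leq D\alpha(G)$.
\end{proof}

The next lemma turns a weighted graph into an unweighted graph without short cycles. The method of blowing up and then deleting edges at random was used in this context by R\"odl~\cite{Ro}.

\begin{lemma} \label{sparsify}
Let $\beta > 0$, let $\Gamma$ be a finite graph in which loops are allowed, and let $p$ be a probability measure on $V(\Gamma)$ such that every set of measure at least $\beta$ spans an edge or a loop. For all large $N$ there are a graph $F$ on $N$ vertices, with girth at least five and $\alpha(F) \leq 3\beta N$, and a homomorphism $\phi : F \to \Gamma$ with $\big||\phi^{-1}(i)|-p(i)N\big| \leq 1$ for all $i \in V(\Gamma)$.
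\end{lemma}

\begin{proof}
Discard the vertices of measure zero. Choose $\phi : [N] \to V(\Gamma)$ with fibres of the required sizes, and let $F_0$ consist of all pairs of distinct vertices which are mapped to an edge or a loop. If $U \subseteq [N]$ has size at least $2\beta N$, then the vertices $i$ with $|U \cap \phi^{-1}(i)| \geq \frac\beta2|\phi^{-1}(i)|$ have total measure at least $\beta$. So $U$ spans at least $cN^2$ edges of $F_0$, where $c > 0$ does not depend on $U$ or $N$.

Keep each edge of $F_0$ independently with probability $2/(cN)$. The probability that some such $U$ becomes independent is at most $2^Ne^{-2N}$, and the expected number of cycles of length three or four is bounded. So some outcome has independence number at most $2\beta N$ and at most $\beta N$ such cycles. Deleting an edge from each of these cycles gives $F$.
\end{proof}

Taking $\Gamma$ to be a single looped vertex gives graphs of every large order with girth at least five and arbitrarily small independence ratio. We also need a version in which adjacent vertices are nearly antipodal, as in~\cite{BE}.

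\begin{lemma} \label{borsuk}
For all $\beta, \eps > 0$ there are a graph $F$ with girth at least five and $\alpha(F) \leq 3\beta|V(F)|$, an integer $k$, and unit vectors $v_x \in \R^k$ for $x \in V(F)$, such that $|v_x+v_y| \leq \eps$ for every $xy \in E(F)$.
\end{lemma}

\begin{proof}
By concentration of measure, if $k$ is large then the $\eps/4$-neighbourhood of any subset of the unit sphere in $\R^k$ of normalised measure at least $\beta$ has measure greater than $1/2$. This neighbourhood meets its own negative, so the subset contains two points whose sum has length at most $\eps/2$. Divide the sphere into finitely many measurable cells of diameter at most $\eps/4$, pick a point in each, and join two cells if the sum of their chosen points has length at most $\eps$. Apply Lemma~\ref{sparsify} to this graph, and let $v_x$ be the point chosen in the cell $\phi(x)$.
\end{proof}

\subsection{Lipschitz functions and juntas}

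For a finite set $I$ we equip $\R^k \times \R^I$ with the standard Gaussian measure and the norm
\begin{equation} \label{eq:norm}
\|(\zeta,\xi)\| := \max\Big\{|\zeta|,\ \max_{x \in I}|\xi_x|\Big\},
\end{equation}
where $|\zeta|$ is the Euclidean length. The following is a variant of the continuous forms of Friedgut's junta theorem~\cite{Fr} due to Austin~\cite{Au} and Bouyrie~\cite{Bo}. It is proved in the Appendix by their hypercontractive method. What matters for us is that $M$ is independent of $k$ and $I$, and that one set $J$ serves for all values of $\zeta$.

\begin{lemma} \label{junta}
For every $\tau > 0$ there is a positive integer $M$ such that the following holds for all $k$ and $I$. If $g : \R^k \times \R^I \to \R$ is bounded and $1$-Lipschitz for the norm~\eqref{eq:norm}, then there are a set $J \subseteq I$ with $|J| \leq M$ and a function $h$, depending only on $\zeta$ and $(\xi_x)_{x \in J}$, with $\|g-h\|_{L^2} \leq \tau$.
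\end{lemma}

\subsection{Weighted fractional matchings and absorbers}

The two results here are needed only for Theorem~\ref{tiling}. The first is a special case of the weighted fractional matching lemma of Balogh, McDowell, Molla and Mycroft.

\begin{lemma}[{\cite[Lemma~2.10]{BMMM}}] \label{fractional}
If $R$ is a graph on $[k]$ with $\delta(R) \geq k/3$, then there are weights $w_{ij} \geq 0$ on the ordered pairs of adjacent vertices such that $\sum_{j \in N(i)} (w_{ij}+2w_{ji})/3 = 1$ for every $i$.
\end{lemma}

Call a set of vertices \emph{tileable} if it induces a graph with a perfect triangle-tiling. An \emph{absorber} for a set $S$ of three vertices is a set $L$, disjoint from $S$, such that $L$ and $L \cup S$ are both tileable. We use the triangle case of a lemma of Nenadov and Pehova.

\begin{lemma}[{\cite[Lemma~2.2]{NP}}] \label{absorbing}
Suppose that $1/n \ll \nu \ll \beta, 1/t$. Let $G$ be a graph on $n$ vertices in which every set of three vertices has at least $\beta n$ pairwise disjoint absorbers of size $3t$. Then there is a set $W$ of at most $\beta n$ vertices such that $W \cup U$ is tileable whenever $U \subseteq V(G) \sm W$, $|U| \leq \nu n$ and $3$ divides $|W|+|U|$.
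\end{lemma}

\section{Hooks in dense pairs} \label{sec:hooks}

Here we prove Theorem~\ref{hook}, starting with part~(a). Above density $1/4$, an average edge of $G[A]$ and an average edge of $G[B]$ are joined by more than one edge, and each way in which this can happen leads to a hook.

\begin{proof}[Proof of Theorem~\ref{hook}(a)]
Let $D := \lceil 6/\eta \rceil$ and $\gamma \ll \eta$. Let $F_A \subseteq G[A]$ and $F_B \subseteq G[B]$ be given by Lemma~\ref{nearregular}, and consider the ordered quadruples $(x,y,z,w)$ with $xy \in E(F_A)$ and $zw \in E(F_B)$. There are at most $N := D^2|A||B|$ of them. Each of the four pairs $xz, xw, yz, yw$ is an edge of $G$ for at least
$$D^2\big(e(A,B)-2D\gamma|A||B|\big) \geq (1/4+\eta/2)N$$
quadruples. If $r$ is the number of edges among the four pairs, then the sum of $\binom r2 \geq r-1$ over all quadruples is therefore at least $2\eta N$. So some two of the four pairs are both edges for at least $\eta N/3$ quadruples, which we call \emph{good}. After exchanging $x$ with $y$, or $z$ with $w$, if necessary, the two pairs are
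$$\text{(i) } xz \text{ and } yw, \qquad \text{(ii) } xz \text{ and } yz, \qquad \text{or} \qquad \text{(iii) } xz \text{ and } xw.$$

Suppose that (i) or (ii) holds. Fix a vertex $y$ which is the second entry of at least $\eta D^2|B|/3$ good quadruples. For each neighbour $x$ of $y$ in $F_A$, let $B_x$ be the set of $z \in B$ such that $(x,y,z,w)$ is good for some $w$. Then $\sum_x |B_x| \geq \eta D|B|/3 \geq 2|B|$. By Lemma~\ref{overlap} there are distinct $x$ and $x'$ for which $Z := B_x \cap B_{x'}$ has size at least $|B|/D^2 > 2\gamma|B|$. Every vertex of $Z$ is adjacent to $x$ and $x'$, and $G[Z]$ contains a cherry, with centre $z$ say.

In case~(i), since $z \in B_x$, some $w' \in B$ is adjacent to both $z$ and $y$. Choosing an end $w \neq w'$ of the cherry completes an $(A,B)$-hook. In case~(ii) the cherry in $Z$ is completely joined to $xyx'$, and two completely joined cherries contain a hook. In case~(iii), the argument for~(ii) with $A$ and $B$ interchanged again gives two completely joined cherries.
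\end{proof}

We now describe the idea for part~(b). Each vertex $z \in B$ receives a half-space, which cuts out a set $O_z$ of vertices of the graph $F$ from Lemma~\ref{borsuk}. The neighbourhood of $z$ corresponds to a random half of $O_z$. Adjacent vertices of $B$ have almost the same half-space but opposite random halves, apart from some exceptional vertices where the halves may overlap. Exceptions are needed to destroy the large independent sets in $B$. However, Lemma~\ref{junta} shows that each large set can be destroyed with a bounded set of exceptions, fixed before the half-space is chosen. A hook would require the half-space to contain both ends of one of boundedly many edges of $F$, and this is unlikely because these ends are nearly antipodal. Juntas were previously used to describe independent sets in product graphs by Dinur, Friedgut and Regev~\cite{DFR}.

\begin{proof}[Proof of Theorem~\ref{hook}(b)]
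Choose $\mu > 0$ so that a standard normal variable $X$ satisfies $\mathbb{P}(X > 2\mu)^2 \geq 1/4-\eta/2$. Put $\beta := \gamma/4$ and $\tau := \mu\sqrt\beta/4$, take $M$ from Lemma~\ref{junta}, and put $\eps := \mu\sqrt\beta/(2M)$. Let $F$, $k$ and the vectors $v_x$ be given by Lemma~\ref{borsuk}, and write $I := V(F)$.

Let $\Gamma$ be the graph whose vertices are the pairs $(Z,O)$ with $Z \subseteq O \subseteq I$, in which two possibly equal vertices $(Z,O)$ and $(Z',O')$ are adjacent when
\begin{enumerate}[label=(E\arabic*), noitemsep]
\item \label{E1} $Z \subseteq O'$ and $Z' \subseteq O$, and
\item \label{E2} no vertex of $O \cup O'$ has two distinct $F$-neighbours in $Z \cap Z'$.
\end{enumerate}
Map each point $(\zeta,\xi) \in \R^k \times \R^I$ to the vertex of $\Gamma$ given by
$$Z := \{x \in I : \langle v_x,\zeta\rangle > 2\mu \text{ and } \xi_x > 2\mu\}, \qquad O := \{x \in I : \langle v_x,\zeta\rangle > 0\},$$
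and let $p$ be the image of the Gaussian measure under this map. For each $x \in I$, the pairs with $x \in Z$ have measure at least $1/4-\eta/2$.

We claim that every subset of $V(\Gamma)$ of measure at least $\beta$ spans an edge or a loop. Let $S \subseteq \R^k \times \R^I$ be the preimage of such a subset. With distances taken in the norm~\eqref{eq:norm}, the function
$$g := \max\{0,\ \mu-\dist(\,\cdot\,,S)\}$$
is bounded and $1$-Lipschitz. Obtain $J$ and $h$ from Lemma~\ref{junta}, and let $\sigma$ be the map which negates the coordinates $\xi_x$ with $x \notin J$ and fixes all other coordinates. Since $\sigma$ preserves both the measure and $h$, we have $\|g-g\circ\sigma\|_{L^2} \leq 2\tau$. As $g = \mu$ on $S$, the points of $S$ at which $g\circ\sigma$ vanishes have measure at most $4\tau^2/\mu^2 = \beta/4$.

Call $\zeta$ \emph{bad} if $\langle v_x+v_y,\zeta\rangle > \mu$ for some cherry $xyx'$ of $F$ with $x,x' \in J$. Since $F$ has no $4$-cycle, there are at most $M^2$ such triples $(x,y,x')$. Each of the inner products has mean zero and variance at most $\eps^2$. By Chebyshev's inequality, $\zeta$ is bad with probability at most $M^2\eps^2/\mu^2 = \beta/4$.

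We may therefore pick $(\zeta,\xi) \in S$ such that $\zeta$ is not bad and $g(\sigma(\zeta,\xi)) > 0$. The latter gives a point $(\zeta',\xi') \in S$ with
$$|\zeta-\zeta'| < \mu \qquad \text{and} \qquad |\xi_x+\xi'_x| < \mu \ \text{ for all } x \notin J.$$
Let $(Z,O)$ and $(Z',O')$ be the images of these two points. Since the $v_x$ are unit vectors, the first inequality gives~\ref{E1}, and also shows that $\langle v_y,\zeta\rangle > -\mu$ for every $y \in O \cup O'$. The second gives $Z \cap Z' \subseteq J$. If some $y \in O \cup O'$ had distinct neighbours $x,x' \in Z \cap Z'$, then $x,x' \in J$ and $\langle v_x+v_y,\zeta\rangle > 2\mu-\mu$, so $\zeta$ would be bad. Thus~\ref{E2} holds too, and the claim is proved.

We can now define $G$. Let $G[B]$ be obtained from $\Gamma$ and $p$ by Lemma~\ref{sparsify}, and write $\phi(z) = (Z_z,O_z)$ for $z \in B$. Let $G[A]$ consist of $\lfloor |A|/|I| \rfloor$ disjoint copies of $F$ and fewer than $|I|$ isolated vertices. Let $\pi : A \to I$ identify each copy with $F$ and map the isolated vertices arbitrarily. Join $x \in A$ to $z \in B$ precisely when $\pi(x) \in Z_z$.

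Both $G[A]$ and $G[B]$ have girth at least five. When $A$ and $B$ are large we have $\alpha(G[A]) \leq 3\beta|A|+|I| \leq \gamma|A|$ and $\alpha(G[B]) \leq \gamma|B|$, and each vertex of $A$ has at least $(1/4-\eta/2)|B|-|V(\Gamma)| \geq (1/4-\eta)|B|$ neighbours in $B$. Finally, suppose that $xyx'$ and $wzw'$ form an $(A,B)$-hook. The cherry $xyx'$ lies in one copy of $F$, so $\pi(x)$ and $\pi(x')$ are distinct $F$-neighbours of $\pi(y)$, and they lie in $Z_z \cap Z_w$. By~\ref{E1} for the edge $zw'$ we have $\pi(y) \in Z_{w'} \subseteq O_z$. This contradicts~\ref{E2} for the edge $zw$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

We first define $H_2$. Take disjoint sets $X$ and $Y$ of six vertices each, and place on them an $(X,Y)$-hook and a $(Y,X)$-hook which are vertex-disjoint. Add four vertices $u_1,u_2,v_1,v_2$. For each $x \in X$ add four new vertices spanning two disjoint edges, and join all four to $x$, $u_1$ and $u_2$; we say that they are \emph{attached} to $x$. Do the same for each vertex of $Y$, using $v_1$ and $v_2$ instead of $u_1$ and $u_2$. This gives $12+4+48 = 64$ vertices.

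For $\ell \geq 3$, let $H_\ell$ be the join of graphs $J_0,J_1,\dots,J_{\ell-2}$, where $J_0$ consists of $\ell+1$ disjoint copies of $H_2$ and every other $J_s$ consists of $\ell+1$ disjoint cherries. By a \emph{cherry forest} we mean a forest whose components have at most three vertices.

\begin{lemma} \label{rigid}
\leavevmode
\begin{enumerate}[label=(\alph*), noitemsep]
\item $V(H_\ell)$ can be partitioned into $\ell$ sets which induce cherry forests.
\item If $V(H_2)$ is partitioned into sets $A$ and $B$, neither of which spans a cycle of length three or four, then $H_2$ contains an $(A,B)$-hook.
\end{enumerate}
\end{lemma}

\begin{proof}
For~(a) it suffices to consider $H_2$. Take one part to consist of $X$, $u_1$, $u_2$ and the vertices attached to members of $Y$.

For~(b), let $x \in X$. Two of $x,u_1,u_2$ lie in the same part. This part spans no $4$-cycle, so it contains at most one vertex attached to $x$, and hence one of the two edges attached to $x$ lies in the other part. The other part spans no triangle, so it contains none of $x,u_1,u_2$. Thus all of $X$ lies in the part containing $u_1$, and similarly $Y$ lies in a single part. These parts differ because $X \cup Y$ spans a triangle, so one of the two hooks is an $(A,B)$-hook.
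\end{proof}

For the upper bound we identify two configurations of clusters which force $H_\ell$. The first is the one used in~\cite{EHSS}, and the second comes from Theorem~\ref{hook}(a).

\begin{lemma} \label{embed}
Suppose that $1/m \ll \gamma \ll \eps \ll d, 1/\ell$. Let $V_1,\dots,V_t$ be disjoint sets of $m$ vertices in a graph $G$, with $\alpha(G[V_i]) \leq \gamma m$ for each $i$, such that every pair $(V_i,V_j)$ is $\eps$-regular of density at least $d$. Call a pair \emph{heavy} if its density is at least $1/2+d$. Then $G$ contains $H_\ell$ if either
\begin{enumerate}[label=(\alph*), noitemsep]
\item some $q$ of the sets are pairwise heavy, where $t+q \geq 2\ell$, or
\item $t = \ell$, $d(V_1,V_2) \geq 1/4+d$, and all other pairs are heavy.
\end{enumerate}
\end{lemma}

\begin{proof}
In case~(a) we may discard sets so that $q \leq \ell$ and $t = 2\ell-q$. So $t \leq 2\ell$ in both cases. Let $D := \lceil 2d^{-2\ell} \rceil$. Given sets $U_j \subseteq V_j$ of size at least $\sqrt\eps m$, the following hold for each $i$.
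\begin{enumerate}[label=(\roman*), noitemsep]
\item Some vertex of $U_i$ has at least $d|U_j|/2$ neighbours in $U_j$ for every $j \neq i$.
\item Some cherry in $U_i$ has at least $|U_j|/D^2$ common neighbours in $U_j$ for every $j$ such that $(V_i,V_j)$ is heavy.
\end{enumerate}
Indeed, all but at most $2\ell\eps m$ vertices of $U_i$ have at least $(d(V_i,V_j)-\eps)|U_j|$ neighbours in every other $U_j$, which proves~(i). There are more than $D\gamma m$ such vertices, so among them we find a vertex $y$ with neighbours $x_1,\dots,x_D$. Take products over those $j$ for which $(V_i,V_j)$ is heavy. For these $j$ we have $|N(x_s) \cap N(y) \cap U_j| \geq d|U_j|$, so each of the $D$ sets $\prod_j (N(x_s) \cap N(y) \cap U_j)$ occupies at least a $d^{2\ell}$-proportion of $\prod_j U_j$. By Lemma~\ref{overlap} two of them meet in at least a $D^{-2}$-proportion. The intersection is a product set, so the same bound holds in each factor. This proves~(ii).

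We embed $H_\ell$ into the clusters one cluster at a time, starting with $U_j = V_j$ for all $j$. Each time we choose a vertex by~(i) or a cherry by~(ii), we remove it from $U_i$, and for each cluster $V_j$ not yet reached we shrink $U_j$ to the common neighbourhood. The number of steps is bounded in terms of $\ell$, so the sets $U_j$ always have size at least $cm$ for some $c = c(d,\ell) > 0$, and we may assume that $\eps \ll c$.

In case~(a), take the cherry forests from Lemma~\ref{rigid}(a) and split $\ell-q$ of them into two independent sets each. Using~(i), embed these $t-q$ independent sets in the clusters outside the pairwise heavy family. Then use~(ii) to embed the other $q$ cherry forests in the remaining clusters.

In case~(b), use~(ii) to embed $J_1,\dots,J_{\ell-2}$ in $V_3,\dots,V_\ell$. It remains to find $\ell+1$ disjoint copies of $H_2$ in $U_1 \cup U_2$, and for this it is enough to find one copy whenever $|U_1|,|U_2| \geq cm/2$. By regularity we can choose $u_1,u_2 \in U_1$ and $v_1,v_2 \in U_2$ so that
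$$N_2 := N(u_1) \cap N(u_2) \cap U_2 \qquad \text{and} \qquad N_1 := N(v_1) \cap N(v_2) \cap U_1$$
have size at least $d^2cm/8$. Let $A$ consist of the vertices of $U_1 \sm \{u_1,u_2\}$ with at least $d|N_2|/2$ neighbours in $N_2$, and define $B \subseteq U_2$ symmetrically. Even after deleting six vertices, $A$ and $B$ have size at least $cm/3$, so the density between them is at least $1/4+d/2$. Two applications of Theorem~\ref{hook}(a) give an $(A,B)$-hook and a $(B,A)$-hook which are vertex-disjoint. Each of their twelve vertices has at least $d^3cm/16$ neighbours in the appropriate set $N_1$ or $N_2$. As $\gamma \ll c,d$, we can choose the edges attached to it greedily among these neighbours.
\end{proof}

The next lemma finds one of the two configurations in the reduced graph. It refines the weighted Tur\'an argument of~\cite{EHSS}, using the method of Motzkin and Straus~\cite{MS}. We also use P\'osa's theorem~\cite{Po} that the vertex set of any graph $L$ can be partitioned into at most $\alpha(L)$ cycles, edges and single vertices. (An end of a longest path lies in such a piece together with all of its neighbours, and deleting this piece reduces the independence number.)

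\begin{lemma} \label{turan}
Let $\ell \geq 2$, and let $(a_{ij})$ be a symmetric $k \times k$ matrix with entries in $[0,1]$ and zero diagonal such that $k^{-2}\sum_{i,j} a_{ij} > \frac{7\ell-13}{7\ell-6}$. Then there is a set $I \subseteq [k]$ of some size $t$, with $a_{ij} > 0$ for all distinct $i,j \in I$, such that either
\begin{enumerate}[label=(\alph*), noitemsep]
\item some $q$ elements of $I$ pairwise satisfy $a_{ij} \geq 1/2$, where $t+q \geq 2\ell$, or
\item $t = \ell$, one pair in $I$ has $a_{ij} > 1/4$, and all other pairs in $I$ have $a_{ij} \geq 1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Among the probability vectors $x$ maximising $\sum_{i,j} a_{ij}x_ix_j$, choose one whose support $I$ is smallest. Then $a_{ij} > 0$ for distinct $i,j \in I$, since otherwise the objective is affine as weight moves between $i$ and $j$, and one of them could be removed from the support. Define
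$$Q(y) := \sum_{i,j}(1-a_{ij})y_iy_j \qquad \text{and} \qquad \kappa(U) := \max_y \Big(2\sum_i y_i-Q(y)\Big),$$
where the maximum is over non-negative vectors supported on $U$. We have $Q(x) < 7/(7\ell-6)$, so taking $y = x/Q(x)$ gives
\begin{equation} \label{eq:kappa}
\kappa(I) > \ell-6/7.
\end{equation}
Since $Q$ has non-negative coefficients, $\kappa$ is subadditive over disjoint unions.

Let $L$ be the graph on $I$ formed by the pairs with $a_{ij} < 1/2$. A single vertex has $\kappa = 1$. For a pair we have $Q(y) \geq (1-a_{ij}/2)(y_i+y_j)^2$, and so $\kappa(\{i,j\}) \leq 2/(2-a_{ij})$; for an edge of $L$ this is at most $4/3$. If $y$ is supported on a cycle $12\dots r$ of $L$, or on a cherry $123$ of $L$, then respectively
$$2Q(y) \geq \sum_{i \bmod r}(y_i+y_{i+1})^2 \qquad \text{or} \qquad 2Q(y) \geq y_1^2+(y_1+y_2)^2+(y_2+y_3)^2+y_3^2.$$
In both cases the quantities being squared add up to $2\sum_i y_i$. Since $s-s^2/2 \leq 1/2$ for all $s$, we get $\kappa \leq r/2$ for the cycle and $\kappa \leq 2$ for the cherry.

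Assume that~(a) fails, so that $t+\alpha(L) \leq 2\ell-1$. By P\'osa's theorem, $I$ splits into $s \leq \alpha(L)$ pieces, of which $b$ are edges of $L$, $c$ are cycles of $L$ and the rest are single vertices. Adding our bounds over the pieces gives
$$\kappa(I) \leq \frac{t+s}{2}-\frac b6-\frac c2.$$
Now~\eqref{eq:kappa} forces $t+s = 2\ell-1$, $c = 0$ and $b \leq 2$. Then $t = s+b$, so $b$ is odd, and hence $b = 1$ and $t = \ell$. If $L$ had two disjoint edges we would have $\kappa(I) \leq \ell-4/3$, and if it had a cherry we would have $\kappa(I) \leq \ell-1$. So $L$ has exactly one edge $ij$. Finally $\kappa(I) \leq \ell-2+2/(2-a_{ij})$, which with~\eqref{eq:kappa} gives $a_{ij} > 1/4$. So~(b) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For the upper bound, fix $\omega > 0$ and take
$$1/n \ll \gamma \ll 1/T \ll \eps \ll d \ll \omega, 1/\ell.$$
Let $G$ be a graph on $n$ vertices with $\alpha(G) \leq \gamma n$ and at least $\left(\frac{7\ell-13}{14\ell-12}+\omega\right)n^2$ edges, and apply Theorem~\ref{reglem}. By~\eqref{eq:reduced}, the numbers $a_{ij} := \max\{d_{ij}-d,0\}$ satisfy the hypothesis of Lemma~\ref{turan}. The clusters indexed by the resulting set $I$ satisfy~(a) or~(b) of Lemma~\ref{embed} in $G'$, with $2T\gamma$ in place of $\gamma$. So $G$ contains $H_\ell$.

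For the lower bound, fix $\eta,\gamma > 0$ and let $n$ be large. Divide $n$ vertices into classes $V_1,V_2$ of size $4n/(7\ell-6)$ and $V_3,\dots,V_\ell$ of size $7n/(7\ell-6)$. On $V_1 \cup V_2$ place the graph from Theorem~\ref{hook}(b) with no $(V_1,V_2)$-hook. On each other class $V_i$ place a graph with girth at least five and independence number at most $\gamma|V_i|$. Completely join every pair of classes other than $\{V_1,V_2\}$. The resulting graph $G$ has $\alpha(G) \leq \gamma n$ and
$$\frac{2e(G)}{n^2} \geq 1-\frac{2\cdot 4^2+2\cdot\frac34\cdot 4^2+7^2(\ell-2)}{(7\ell-6)^2}-\eta = \frac{7\ell-13}{7\ell-6}-\eta.$$
It remains to check that $G$ is $H_\ell$-free. For $\ell = 2$ this follows from Lemma~\ref{rigid}(b).

Suppose that $\ell \geq 3$ and that $G$ contains $H_\ell$. Say that $J_s$ \emph{owns} a class if it has at least two vertices there. No class spans a $4$-cycle, so each class has at most one owner. At most $\ell$ vertices of $J_s$ lie in classes which it does not own, so one of the $\ell+1$ copies which make up $J_s$ lies entirely in classes owned by $J_s$. Thus each $J_s$ owns a class, and $J_0$ owns at least two because $H_2$ contains a triangle. As there are only $\ell$ classes, $J_0$ owns exactly two, every other $J_s$ owns exactly one, and every class has an owner.

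If $J_0$ owns $V_1$ and $V_2$, then Lemma~\ref{rigid}(b) gives a $(V_1,V_2)$-hook. Otherwise $V_1$ and $V_2$ have different owners. Every class contains a cherry of its owner, where for $J_0$ we again use Lemma~\ref{rigid}(b). So a cherry in $V_1$ is completely joined to a cherry in $V_2$, which also gives a $(V_1,V_2)$-hook. Both cases contradict the choice of $G$.
\end{proof}

\section{Proof of Theorem~\ref{tiling}}

Fix a graph $H$ of vertex arboricity two and write $\theta := \theta(H)$. Our first lemma extends the outline given for $K_4$ in~\cite[Section~5]{BMMM}.

\begin{lemma} \label{almost}
Suppose that $1/n \ll \gamma \ll 1/T \ll \eps \ll d \ll \omega, 1/|V(H)|$. Let $G$ be an $H$-free graph on $n$ vertices with $\delta(G) \geq (4\theta/3+\omega)n$ and $\alpha(G) \leq \gamma n$, and apply Theorem~\ref{reglem} to $G$. Then
\begin{enumerate}[label=(\alph*), noitemsep]
\item the reduced graph $R$ is connected,
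\item if $ij \in E(R)$, and $X \subseteq V_i$ and $Y \subseteq V_j$ have size at least $\eps m$, then some triangle has one vertex in $X$ and two in $Y$, and
\item some triangle-tiling in $G$ leaves at most $3\eps n$ vertices uncovered.
\end{enumerate}
\end{lemma}

\begin{proof}
Each graph $G[V_i \cup V_j]$ is $H$-free and has independence number at most $2T\gamma m$, so $d_{ij}m^2 \leq (\theta+d)(2m)^2$. By~\eqref{eq:reduced},
$$\delta(R) \geq \frac{4\theta/3+\omega-2d}{4\theta+4d}\,k > \frac k3.$$

Suppose that $R$ contains a triangle. Split $V(H)$ into two independent sets and a set inducing a forest. As in the proof of Lemma~\ref{embed}, we can embed the independent sets in two clusters of the triangle so that they are completely joined to each other and have more than $|V(H)|\gamma n$ common neighbours in the third cluster. These common neighbours induce a graph of chromatic number greater than $|V(H)|$. This graph has a subgraph of minimum degree at least $|V(H)|$ and so contains the forest, giving a copy of $H$. Hence $R$ is triangle-free. The ends of any edge of $R$ then have disjoint neighbourhoods, so each component has more than $2k/3$ vertices. This proves~(a).

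For~(b), some vertex of $X$ has at least $(d-\eps)\eps m > \gamma n$ neighbours in $Y$, and these span an edge. For~(c), take weights $w_{ij}$ from Lemma~\ref{fractional}. For each ordered edge $ij$ we greedily choose $\lfloor (1-\eps)w_{ij}m/3 \rfloor$ triangles with one vertex in $V_i$ and two in $V_j$, keeping all chosen triangles disjoint. This is possible by~(b), since each cluster always has at least $\eps m$ unused vertices. At most $2\eps n+3k^2 \leq 3\eps n$ vertices are left over.
\end{proof}

To cover the remaining vertices we build absorbers by moving along walks in $R$. Arguments of this kind come from the lattice-based absorbing method, which was applied to graphs with sublinear independence number by Han, Morris, Wang and Yang~\cite{HMWY}.

\begin{proof}[Proof of Theorem~\ref{tiling}]
Take
$$1/n \ll \gamma \ll \nu \ll \beta \ll 1/T \ll \eps \ll d \ll \omega, 1/|V(H)|,$$
apply Theorem~\ref{reglem} to $G$, and label the clusters so that $12 \in E(R)$. Say that a vertex \emph{sees} $j$ if it has at least $dm/2$ neighbours in $V_j$, and that two vertices are \emph{close} if they have at least $d^2m/4$ common neighbours. Since $\delta(G) \geq \omega n$, every vertex of $G$ sees some $j$. Regularity gives the following.
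\begin{itemize}
\item[$(*)$] If $u$ sees $j$, and $j\,i\,j'$ is a walk in $R$, then all but at most $2\eps m$ vertices of $V_i$ are close to $u$ and see $j'$.
\end{itemize}
Say that $u$ has \emph{type} $c \in \{1,2\}$ if there is a walk $j_0i_1j_1\dots i_sj_s$ in $R$ with $1 \leq s \leq k$ such that $u$ sees $j_0$, $i_s = c$ and $j_s = 3-c$. Every vertex has at least one type: by Lemma~\ref{almost}(a) we can follow a path from $j_0$ to $1$, step to $2$, and step back to $1$ if this is needed to make the length even. Also, a vertex which sees $3-c$ has type $c$, so all but at most $\eps m$ vertices of $V_c$ have type $c$.

We claim that every triple $S = \{a_1,a_2,a_3\}$ has an absorber of size $21T$ which avoids any given set of at most $\eps m$ vertices. All vertices chosen below are to be distinct and to lie outside $S$ and the given set.

Suppose first that $a_1,a_2,a_3$ have types $c_1,c_2,c_3$ which are not all equal. For each $r$, take the walk witnessing the type of $a_r$. Starting from $a_r$, use $(*)$ to choose vertices in $V_{i_1},\dots,V_{i_{s-1}}$ in turn, so that the vertex in $V_{i_h}$ is close to its predecessor and sees $j_h$. The last vertex of this sequence is close to all but at most $2\eps m$ vertices of $V_{c_r}$. By Lemma~\ref{almost}(b) we can therefore extend the three sequences by vertices $b_r \in V_{c_r}$, each close to its predecessor, such that $b_1b_2b_3$ is a triangle. For each two consecutive vertices of a sequence, choose an edge in their common neighbourhood, which is possible as $\alpha(G) \leq \gamma n$. Let $L$ be the set of all chosen vertices, so that $|L| \leq 9k$. Combining each chosen edge with the later of its two vertices tiles $L$. Combining it with the earlier one, and adding $b_1b_2b_3$, tiles $L \cup S$. So $L$ is an absorber.

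Otherwise we may assume by symmetry that $a_1,a_2,a_3$ all have type $1$. By Lemma~\ref{almost}(b) there is a triangle $p_1p_2p_3$ in which $p_1$ has type $1$ and $p_2,p_3$ have type $2$. The previous paragraph gives absorbers $L'$ and $L''$ for $\{a_1,a_2,p_2\}$ and $\{a_3,p_1,p_3\}$, disjoint from each other and from these six vertices. Then $L' \cup L'' \cup \{p_1,p_2,p_3\}$ is an absorber for $S$ of size at most $18k+3 \leq 21T$. In either case we add disjoint triangles until the size is exactly $21T$. This proves the claim.

As $21T\lceil\beta n\rceil \leq \eps m$, every triple has at least $\beta n$ pairwise disjoint absorbers of size $21T$. Let $W$ be the set given by Lemma~\ref{absorbing}. Apply Lemma~\ref{almost}(c) to $G-W$, with $\omega/2$ and $2\gamma$ in place of $\omega$ and $\gamma$, and with new constants $T'$ and $\eps'$ satisfying $\gamma \ll 1/T' \ll \eps' \ll \nu$. We obtain a triangle-tiling of $G-W$ whose uncovered set $U$ has size at most $\nu n$. Since $3$ divides $n$, it divides $|W|+|U|$. So $W \cup U$ is tileable, and $G$ has a perfect triangle-tiling.
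\end{proof}

\section{Constructions and questions} \label{sec:questions}

A triangle-free set of more than $2n/3$ vertices rules out a perfect triangle-tiling. Balogh, McDowell, Molla and Mycroft~\cite[Section~5]{BMMM} used an unbalanced Bollob\'as-Erd\H{o}s graph to obtain such a set in a $K_4$-free graph with minimum degree $(1/6-o(1))n$ and sublinear independence number. So Theorem~\ref{tiling} is sharp for $K_4$.

The same idea shows that it is sharp for $H_2$. Let $1/n \ll \gamma \ll \eta \ll 1$, and take the graph from Theorem~\ref{hook}(b) with $|A| = 2n/3+1$ and $|B| = n/3-1$. By Theorem~\ref{hook}(a), at most $\eta|B|$ vertices of $B$ have $(1/4+\eta)|A|$ or more neighbours in $A$. Let $B^-$ be the set of vertices of $B$ with fewer than $|A|/8$ neighbours in $A$. Counting edges gives
$$(1/4-\eta)|B| \leq \eta|B|+(1/4+\eta)|B|-|B^-|/8,$$
so $|B^-| \leq 24\eta|B|$. Delete all edges of $G[B]$ which meet $B^-$, and join $B^-$ completely to $A$. No hook can use a vertex of $B^-$, so the new graph is $H_2$-free by Lemma~\ref{rigid}(b). It has minimum degree at least $(1/12-\eta)n$ and independence number at most $9\eta n$, and $A$ is triangle-free.

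In~\cite[Question~5.4]{BMMM} the corresponding threshold is sought for perfect $K_k$-tilings in $K_{k+1}$-free graphs. Theorem~\ref{tiling} answers this for $k = 3$. For $k \geq 4$ the threshold is $(2\theta(K_{k+1})+o(1))n$, above which there are no such graphs at all. For even $k$ this follows from the construction in~\cite{BMMM}. For $k = 2\ell-1 \geq 5$, the $K_{2\ell}$-free graph of~\cite{EHSS} has minimum degree $(2\theta(K_{2\ell})-o(1))n$ and a triangle-free class of size $3n/(3\ell-2) > 2n/k$, so it has no perfect $K_k$-tiling.

Theorem~\ref{main} does not describe the whole set of Ramsey-Tur\'an densities, and we do not know whether each interval in Theorem~\ref{known} contains only finitely many of them.

\begin{question}
Does $\theta(H)$ take infinitely many values in $[0,1/8]$? Is there a graph $H$ with $0 < \theta(H) < 1/16$?
\end{question}

\section{Appendix}

Here we prove Lemma~\ref{junta}. Let $(P_t)_{t \geq 0}$ be the Ornstein-Uhlenbeck semigroup on $\R^k \times \R^I$, which multiplies each Hermite polynomial of degree $r$ by $e^{-tr}$. Write $\partial_x$ for the derivative with respect to $\xi_x$, and $\|\cdot\|_p$ for the Gaussian $L^p$-norm. For $J \subseteq I$, let $E_J$ denote conditional expectation given $\zeta$ and $(\xi_x)_{x \in J}$. Expansion in Hermite polynomials gives the following standard facts for Lipschitz functions $f$ (see~\cite{BGL}):
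\begin{equation} \label{eq:hermite}
\|f-P_tf\|_2^2 \leq t\,\mathbb{E}|\nabla f|^2, \qquad \|f-E_Jf\|_2^2 \leq \sum_{x \in I \sm J}\|\partial_xf\|_2^2, \qquad \partial_xP_tf = e^{-t}P_t\partial_xf.
\end{equation}
We also need Nelson's hypercontractive inequality.

\begin{theorem}[\cite{Ne}] \label{nelson}
If $t > 0$ and $p = 1+e^{-2t}$, then $\|P_tf\|_2 \leq \|f\|_p$ for every $f \in L^p$.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{junta}]
Put $t := \tau^2/4$ and $p := 1+e^{-2t} < 2$, and choose $M$ with $M^{1-2/p} \leq \tau^2/4$. By Rademacher's theorem $g$ is differentiable almost everywhere, and its gradient has norm at most $1$ in the norm dual to~\eqref{eq:norm}. That is,
$$|\nabla_\zeta g|+\sum_{x \in I}|\partial_xg| \leq 1$$
almost everywhere. In particular $|\nabla g| \leq 1$, so $\|g-P_tg\|_2 \leq \tau/2$ by~\eqref{eq:hermite}. Also $\sum_x\|\partial_xg\|_1 \leq 1$, so the set $J := \{x \in I : \|\partial_xg\|_1 \geq 1/M\}$ has size at most $M$.

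Let $h := E_JP_tg$. Using in turn~\eqref{eq:hermite}, Theorem~\ref{nelson} and the bound $|\partial_xg| \leq 1$, we obtain
$$\|P_tg-h\|_2^2 \leq \sum_{x \notin J}\|P_t\partial_xg\|_2^2 \leq \sum_{x \notin J}\|\partial_xg\|_p^2 \leq \sum_{x \notin J}\|\partial_xg\|_1^{2/p} \leq M^{1-2/p} \leq \frac{\tau^2}{4}.$$
Hence $\|g-h\|_2 \leq \tau$.
\end{proof}

\end{document}
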